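\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathbb K}
\newcommand{\B}{\mathbb B}
\newcommand{\Sph}{\mathbb S}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\ii}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}

\title[The ratio of consecutive Dirichlet eigenvalues]{The Payne--P\'olya--Weinberger Conjecture for All Consecutive Dirichlet Eigenvalues in Dimensions Two and Three}
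\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $N=2,3$ and every $k\ge1$, we prove that the Dirichlet eigenvalues of a bounded open set in $\R^N$ satisfy $\lambda_{k+1}/\lambda_k\le\lambda_2(\B)/\lambda_1(\B)$, where $\B$ is a ball, and we determine all cases of equality. This settles, in these dimensions, a 1956 conjecture of Payne, P\'olya and Weinberger, which Ashbaugh and Benguria proved for $k\le3$. As a consequence, we find exactly which pairs of numbers can be prescribed as two consecutive Dirichlet eigenvalues of a connected domain. The inequality also holds for Schr\"odinger operators with nonnegative potentials.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

Given a nonempty bounded open set $\Omega\subset\R^N$, denote by
\[
0<\lambda_1(\Omega)\le\lambda_2(\Omega)\le\lambda_3(\Omega)\le\cdots
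\]
its Dirichlet eigenvalues, repeated according to multiplicity. Let $\B$ be the unit ball and $j_{\nu,m}$ the $m$-th positive zero of the Bessel function $J_\nu$. Set
\[
K_N:=\frac{\lambda_2(\B)}{\lambda_1(\B)}=\frac{j_{N/2,1}^2}{j_{N/2-1,1}^2},
\qquad K_2=2.5387\ldots,\qquad K_3=2.0457\ldots.
\]

A basic problem of spectral geometry is to decide how freely the eigenvalues can be chosen by choosing the domain. Colin de Verdi\`ere \cite{CdV} showed that for $N\ge3$ any finite initial part of the Neumann spectrum can be prescribed. For the Dirichlet problem, Chen, Long and Zhang \cite{CLZ} recently proved that the multiplicities of finitely many eigenvalues above the first are arbitrary when $N\ge3$, even among smooth star-shaped domains. The values of the Dirichlet eigenvalues, on the other hand, obey universal inequalities. The oldest of these bounds the ratio of two consecutive eigenvalues.

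\begin{Theorem}\label{thm:ppw}
\cite{PPW,Thompson}
For every bounded open set $\Omega\subset\R^N$ and every $k\ge1$,
\[
\lambda_{k+1}(\Omega)\le\Bigl(1+\frac4N\Bigr)\lambda_k(\Omega).
\]
\end{Theorem}

Payne, P\'olya and Weinberger \cite{PPW} proved this in the plane and proposed the optimal constant. Thompson \cite{Thompson} carried the estimate and the question over to higher dimensions.

\begin{conjecture}[Payne--P\'olya--Weinberger, 1956]
For every $k\ge1$ and every bounded domain $\Omega\subset\R^N$, one has $\lambda_{k+1}(\Omega)\le K_N\lambda_k(\Omega)$.
\end{conjecture}

The first three cases were established by Ashbaugh and Benguria in the early 1990s.

\begin{Theorem}\label{thm:ab}
\cite{AB91,AB92,AB93}
The conjecture holds in every dimension for $k=1,2,3$.
\end{Theorem}

To the best of our knowledge, the conjecture has remained open for all $k\ge4$ and $N\ge2$; see the problem lists in \cite{Ashbaugh,Henrot}. Theorem~\ref{thm:ppw} has been refined by Hile and Protter \cite{HP} and by Yang (see \cite{ChengYang}), who proved in particular that
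\[
\lambda_{k+1}(\Omega)\le\Bigl(1+\frac4N\Bigr)\frac1k\sum_{i=1}^k\lambda_i(\Omega).
\]
These refinements still give the constant $1+4/N$ when $\lambda_1,\dots,\lambda_k$ are nearly equal, and that is where the largest ratios are expected.

In this paper we prove the conjecture for every $k$, in the plane and in three-dimensional space.

\begin{theorem}\label{thm:main}
Let $N\in\{2,3\}$, let $\Omega\subset\R^N$ be a nonempty bounded open set, and let $k\ge1$. Then
\begin{equation}\label{eq:main}
\lambda_{k+1}(\Omega)\le K_N\,\lambda_k(\Omega).
\end{equation}
Equality holds if and only if, up to a set of zero capacity, $\Omega$ is the disjoint union of $k$ open balls $B_1,\dots,B_k$ of equal radius and an open set $\Omega'$ which is empty or satisfies $\lambda_1(\Omega')\ge\lambda_2(B_1)$. The inequality is strict when $\Omega$ is connected and $k\ge2$.
\end{theorem}

For connected domains, \eqref{eq:main} turns out to be the only obstruction to prescribing two consecutive eigenvalues. In particular, the constant cannot be lowered for any $k$.

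\begin{corollary}\label{cor:prescribe}
Let $N\in\{2,3\}$, $k\ge2$ and $0<a\le b$. There is a bounded connected open set $\Omega\subset\R^N$ with
\[
\lambda_k(\Omega)=a,\qquad\lambda_{k+1}(\Omega)=b
\]
if and only if $b<K_Na$.
\end{corollary}

The proof uses neither rearrangements nor nodal domains, and it allows a potential. For $k=1$ the following statement is contained in \cite{AB92}.

\begin{theorem}\label{thm:potential}
Let $N\in\{2,3\}$, let $\Omega\subset\R^N$ be a nonempty open set, and let $0\le V\in L^1_{\rm loc}(\Omega)$. Suppose that the operator $-\Delta+V$ with form domain $H^1_0(\Omega)\cap L^2(V\,dx)$ has compact resolvent. Then its eigenvalues satisfy $\lambda_{k+1}\le K_N\lambda_k$ for every $k\ge1$.
\end{theorem}

\begin{remark}
We do not settle the conjecture for $N\ge4$. The estimates of Section~\ref{sec:inequality} depend on the sizes of the first Bessel zeros, and we use them only for $N=2,3$. The numerical input consists of the tabulated bounds \eqref{eq:numbers}. All other constants are computed exactly and can be checked by hand.
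\end{remark}

The paper is arranged as follows. Section~\ref{sec:overview} recalls the method of Ashbaugh and Benguria and describes our argument. Section~\ref{sec:profile} studies the radial profile of the trial functions. In Section~\ref{sec:inequality} we prove a sharp inequality for complex-valued and quaternion-valued functions on $\R^N$. In Section~\ref{sec:finish} we choose the center of the trial function by a topological argument and deduce the main results. An elementary polynomial inequality is verified in Appendix~\ref{sec:polynomial}.

\medskip
\textbf{Notation}: From now on $N\in\{2,3\}$, and
\[
n=N-1,\quad\nu=\tfrac N2-1,\quad\alpha=j_{\nu,1},\quad\beta=j_{\nu+1,1},\quad\gamma=\beta^2-\alpha^2 .
\]
Thus $\lambda_1(\B)=\alpha^2$ and $\lambda_2(\B)=\beta^2$. From $j_{0,1}=2.40482\ldots$, $j_{1,1}=3.83170\ldots$, $j_{1/2,1}=\pi$ and $j_{3/2,1}=4.49340\ldots$ we have
\begin{equation}\label{eq:numbers}
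\begin{aligned}
5.78&<\alpha^2<5.79,&\quad 8.89&<\gamma<8.90&&\quad(N=2),\\
9.86&<\alpha^2<9.87,&\quad 10.32&<\gamma<10.33&&\quad(N=3).
\end{aligned}
\end{equation}
We put
\[
\K=\C,\quad\mu=1\quad(N=2),\qquad\qquad\K=\HH,\quad\mu=\tfrac45\quad(N=3),
\]
where $\HH$ denotes the quaternions, with imaginary units $\ii_1,\ii_2,\ii_3$. We identify $\R^2$ with $\C$ and $\R^3$ with the imaginary quaternions, so that $\R^N\subset\K$. The algebra $\K$ carries its Euclidean inner product $\langle\cdot,\cdot\rangle$, and $\im U:=U-\operatorname{Re}U$. For $U\in H^1(\R^N;\K)$, write
\[
Q_\lambda(U):=\int_{\R^N}\bigl(|\nabla U|^2-\lambda|U|^2\bigr)\,dx .
\]
Functions in $H^1_0(\Omega)$ are extended by zero. Finally, $r=|x|$ and $t=r^2$.

\section{The approach of Ashbaugh and Benguria and ideas of our proof}\label{sec:overview}

\subsection{The construction of Ashbaugh and Benguria}
Rescale $\Omega$ so that $\lambda_k=\alpha^2$, and let $u_1,\dots,u_k$ be real orthonormal eigenfunctions for $\lambda_1,\dots,\lambda_k$. The goal is to show that $\lambda_{k+1}\le\beta^2$. Following \cite{AB92}, define
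\begin{equation}\label{eq:gdef}
\phi(r)=r^{-\nu}J_\nu(\alpha r),\qquad
g(r)=\begin{cases}c\,\dfrac{J_{\nu+1}(\beta r)}{J_\nu(\alpha r)},&0\le r<1,\\[2mm] 1,&r\ge1,\end{cases}
\end{equation}
where $c>0$ makes $g$ continuous, and set
\[
G(x):=g(|x|)\frac x{|x|}.
\]
The function $\phi$ is the first eigenfunction of $\B$, and the components of $G\phi$ are second eigenfunctions.

For $k=1$, Ashbaugh and Benguria use the $N$ components of $G(x-a)u_1(x)$ as trial functions. As in Weinberger's work \cite{Weinberger}, Brouwer's theorem provides a center $a$ for which all of them are orthogonal to $u_1$. Their total energy is then estimated by symmetrization. For $k=2,3$, the result for $k=1$ is applied to the two nodal domains of $u_2$.

\textbf{The difference between $k=1$ and general $k$}:
\begin{itemize}
\item For a real function $u$ in the span of $u_1,\dots,u_k$, orthogonality of $G(x-a)u$ to this span means $Nk$ equations. There are only $N+k-1$ parameters.
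\item Such a function $u$ changes sign and is not an eigenfunction, so the symmetrization argument does not apply to it.
\end{itemize}

\subsection{Our argument in three steps}\
\par\medskip\noindent
\textbf{Step 1: Complex and quaternionic coefficients.}
We take
\[
U=\sum_{j=1}^ku_jc_j,\quad c_j\in\K,\qquad\qquad\Psi(x)=G(x-a)\,U(x),
\]
where the last product is taken in $\K$. Orthogonality of $\Psi$ to $u_1,\dots,u_k$ becomes a $k\times k$ linear system over $\K$. A winding number ($N=2$) or a Chern number ($N=3$) forces this system to be singular for some $a$. The mechanism is the one behind the Clifford spectrum of noncommuting matrices; see Loring \cite{Loring}.

\medskip\noindent
\textbf{Step 2: An inequality in place of symmetrization.}
For every real $U\in H^1(\R^N)$ we show that
\[
Q_{\beta^2}(GU)\le Q_{\alpha^2}(U).
\]
No equation for $U$ is needed. The nonradial part of $U$ is handled by the IMS localization formula \cite{Simon}, applied to the partition of unity $|G|^2+(1-g^2)=1$. It leaves a positive remainder.

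\medskip\noindent
\textbf{Step 3: Control of the angular momentum.}
When $U$ is $\K$-valued, the energy of $GU$ contains an additional angular momentum term of indefinite sign. This term vanishes for real $U$. Since the eigenfunctions are real, $\im U$ is itself a combination of $u_1,\dots,u_k$, and hence $Q_{\alpha^2}(\im U)\le0$. We are therefore free to add a multiple of this quantity to the right-hand side. After multiplying $U$ on the right by a constant so that $\int_\B\im U\,dx=0$, we prove
\[
Q_{\beta^2}(GU)\le Q_{\alpha^2}(U)+\mu\,Q_{\alpha^2}(\im U).
\]
The new term vanishes for the ground state of the ball, so the constant remains sharp.

\section{The radial profile and radial estimates}\label{sec:profile}

\subsection{Bounds for the profile}
The Bessel equations for $\phi$ and $g\phi$ give
\begin{equation}\label{eq:ode}
g''+\Bigl(\frac nr+\frac{2\phi'}\phi\Bigr)g'+\Bigl(\gamma-\frac n{r^2}\Bigr)g=0,\qquad0<r<1 .
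\end{equation}
The use of the infinite product in the next lemma comes from \cite{AB92}, where the monotonicity of $g$ is proved.

\begin{lemma}\label{lem:profile}
The functions $g$ and $g(r)/r$ are smooth on $[0,1]$. Moreover, $g'>0$ on $[0,1)$, $g'(1)=0$, and on $[0,1]$,
\begin{equation}\label{eq:profile}
g'^2\le\frac{14}5\,(1-g^2),\qquad g^2\le\Gamma:=\frac t2\,(5-4t+t^2).
\end{equation}
\end{lemma}

\begin{proof}
Put $a_m=j_{\nu,m}/\alpha$ and $b_m=j_{\nu+1,m}/\beta$. Bessel zeros increase with the order, and
\[
j_{0,m}>(m-\tfrac14)\pi,\qquad j_{3/2,m}<(m+\tfrac12)\pi;
\]
see \cite[Chapter~XV]{Watson}. For $m\ge2$, these bounds and \eqref{eq:numbers} give $j_{\nu+1,m}/j_{\nu,m}<10/7<\beta/\alpha$. Hence $1<b_m<a_m$ for $m\ge2$. The first factors in the product expansions of the two Bessel functions cancel, so on $[0,1]$,
\[
g(r)=c'r\prod_{m\ge2}\frac{1-t/b_m^2}{1-t/a_m^2},\qquad c'>0 .
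\]
This proves the smoothness, and
\begin{equation}\label{eq:logder}
\frac{g'}g=\frac1r-rS(t),\qquad S(t):=\sum_{m\ge2}\Bigl(\frac2{b_m^2-t}-\frac2{a_m^2-t}\Bigr).
\end{equation}
All Taylor coefficients of $S$ are positive. Thus $S$ is positive, increasing and convex on $[0,1]$.

We read off its endpoint values from \eqref{eq:ode}. Near $r=1$ we have $\phi'/\phi=(r-1)^{-1}+O(1)$. Hence $g'(1)=0$ and $-3g''(1)=\gamma-n$. Near $r=0$ we have
\[
g=c'r\bigl(1-\tfrac12S(0)r^2+O(r^4)\bigr),\qquad\frac{\phi'}\phi=-\frac{\alpha^2r}N+O(r^3),
\]
which gives $(N+2)S(0)=\gamma-2\alpha^2/N$. By \eqref{eq:numbers},
\[
S(1)=1,\qquad S(0)\le\tfrac45,\qquad-g''(1)\le\tfrac{14}5 .
\]
In particular $g'>0$ on $[0,1)$. With $s=1-t$, convexity yields
\begin{equation}\label{eq:Sbound}
S(t)\le1-\frac s5 .
\end{equation}

Differentiating \eqref{eq:logder}, we find $-g''/g=3S-tS^2+2tS'$. At $t=1$ this gives $2S'(1)\le4/5$, so $2S'\le4/5$ on $[0,1]$. Since $3-t-tS\ge1$, it follows from \eqref{eq:Sbound} that
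\[
-\frac{g''}g=3-t-(1-S)(3-t-tS)+2tS'\le3-t-\frac s5+\frac{4t}5=\frac{14}5 .
\]
Therefore $g'^2+\frac{14}5g^2$ is nondecreasing. Its value at $r=1$ is $14/5$, which proves the first inequality in \eqref{eq:profile}.

For the second one, integrate \eqref{eq:logder} and use \eqref{eq:Sbound}:
\[
\log\frac{g^2}t=\int_t^1S\le s-\frac{s^2}{10}\le\log\Bigl(1+s+\frac{s^2}2\Bigr).
\]
The last step holds because the difference vanishes at $s=0$ and has derivative
\[
\frac{s(1-s)(2-s)}{5(2+2s+s^2)}\ge0 .
\]
Finally, $t(1+s+s^2/2)=\Gamma$.
\end{proof}

It follows that $G$ is Lipschitz on $\R^N$, with $0<|G|\le1$ away from the origin. Write
\[
g=\sin\theta,\quad0\le\theta\le\frac\pi2,\qquad\chi:=1-g^2=\cos^2\theta .
\]
By Lemma~\ref{lem:profile}, $\theta$ is Lipschitz and
\begin{equation}\label{eq:theta}
\theta'^2\le\tfrac{14}5\quad(r<1),\qquad\theta'=0\quad(r>1).
\end{equation}

\subsection{The radial forms}
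For $\Lambda\ge0$, let $\mathcal H_\Lambda$ be the space of real functions on $(0,\infty)$ with finite norm
\[
\Bigl(\int_0^\infty\bigl(f'^2+(1+\Lambda r^{-2})f^2\bigr)r^n\,dr\Bigr)^{1/2}.
\]
Since $N\ge2$, the space $C_c^\infty(0,\infty)$ is dense in $\mathcal H_\Lambda$. All the forms below are continuous on $\mathcal H_\Lambda$, so it suffices to check identities and inequalities between them on $C_c^\infty(0,\infty)$. Define
\begin{align*}
q_\Lambda(f)&:=\int_0^\infty\Bigl(f'^2+\frac\Lambda{r^2}f^2-\alpha^2f^2\Bigr)r^n\,dr,\\
\F_\Lambda(f)&:=q_\Lambda(f)-\int_0^\infty\Bigl(\bigl((gf)'\bigr)^2+\frac{\Lambda+n}{r^2}g^2f^2-\beta^2g^2f^2\Bigr)r^n\,dr .
\end{align*}

\begin{lemma}\label{lem:radial}
For $f\in\mathcal H_0$,
\begin{equation}\label{eq:F0}
\F_0(f)=\int_0^1\chi\Bigl(f'-\frac{\phi'}\phi f\Bigr)^2r^n\,dr+\int_1^\infty\Bigl(\gamma-\frac n{r^2}\Bigr)f^2r^n\,dr .
\end{equation}
For $\Lambda\ge n$ and $f\in\mathcal H_\Lambda$,
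\begin{equation}\label{eq:FL}
\F_\Lambda(f)\ge\int_0^\infty P_\Lambda f^2r^{n-2}\,dr,\qquad P_\Lambda:=(\gamma-\theta'^2)t+\Lambda\chi-n .
\end{equation}
\end{lemma}

\begin{proof}
The integrand of $\F_0$ is
\[
\Bigl(\chi f'^2-2gg'ff'+\Bigl(\beta^2g^2-\alpha^2-g'^2-\frac n{r^2}g^2\Bigr)f^2\Bigr)r^n .
\]
For $r>1$ it equals $(\gamma-n/r^2)f^2r^n$. For $r<1$, put $w=\phi'/\phi$, so that $w'+nw/r=-\alpha^2-w^2$. By \eqref{eq:ode}, the integrand equals
\[
\chi(f'-wf)^2r^n+\bigl(r^n(\chi w-gg')f^2\bigr)' .
\]
As $r\uparrow1$ we have $\chi=O((1-r)^2)$, $w=O((1-r)^{-1})$ and $g'=O(1-r)$. Thus the boundary term vanishes, and \eqref{eq:F0} follows.

Next, set $v=f\cos\theta$. The identity $f'^2=((gf)')^2+v'^2-\theta'^2f^2$ gives
\[
\F_\Lambda(f)=\int_0^1\Bigl(v'^2+\frac n{r^2}v^2-\beta^2v^2\Bigr)r^n\,dr+\int_0^\infty P_\Lambda f^2r^{n-2}\,dr .
\]
The function $v(|x|)x_1/|x|$ belongs to $H^1_0(\B)$ and is orthogonal to $\phi$. Since $\lambda_2(\B)=\beta^2$, the first integral is nonnegative. This proves \eqref{eq:FL}.
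\end{proof}

\section{A sharp inequality for complex and quaternionic functions}\label{sec:inequality}

The following proposition is the analytic core of the paper. It involves no domain and no index $k$.

\begin{proposition}\label{prop:key}
Let $U\in H^1(\R^N;\K)$ satisfy $\int_\B\im U\,dx=0$. Then
\begin{equation}\label{eq:key}
Q_{\beta^2}(GU)\le Q_{\alpha^2}(U)+\mu\,Q_{\alpha^2}(\im U).
\end{equation}
Equality holds only if $U$ is a real multiple of $\phi\mathbf 1_\B$.
\end{proposition}

\subsection{Decomposition into spherical harmonics}
We regard $L^2(\Sph^n;\K)$ as a real Hilbert space, and write $\omega$ for the variable on the unit sphere $\Sph^n\subset\K$. For $W:\Sph^n\to\K$, define
\[
\D W:=\sum_\tau\bar\tau\,\omega\,\partial_\tau W,
\]
where $\tau$ runs over an orthonormal basis of the tangent space at $\omega$. Since $\partial_\tau(\omega W)=\tau W+\omega\,\partial_\tau W$, we have
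\begin{equation}\label{eq:angular}
|\nabla_{\Sph^n}(\omega W)|^2=|\nabla_{\Sph^n}W|^2+n|W|^2+2\langle\D W,W\rangle .
\end{equation}

If $N=2$ and $\omega=e^{i\vartheta}$, then $\D=-i\partial_\vartheta$. If $N=3$, then $\bar\tau\omega=\omega\times\tau$, so $\D=\sum_j\ii_jL_j$ with $(L_1,L_2,L_3)=x\times\nabla$. Here $\sum_jL_j^2=\Delta_{\Sph^2}$ and $[L_1,L_2]=-L_3$, together with the cyclic permutations of this relation. In both dimensions it follows that $\D$ is symmetric, annihilates constants, maps real functions to imaginary ones, and satisfies
\begin{equation}\label{eq:Dsquare}
\D^2+(N-2)\D=-\Delta_{\Sph^n}.
\end{equation}

Fix $\ell\ge1$ and put $\Lambda=\ell(\ell+N-2)$. By \eqref{eq:Dsquare}, $\D$ preserves the space of $\K$-valued spherical harmonics of degree $\ell$, and its eigenvalues there are at most $\ell$. For a real harmonic $Y$ of degree $\ell$, set $Y^*=\Lambda^{-1/2}\D Y$. Then $Y^*$ is imaginary, and \eqref{eq:Dsquare} shows that $Y\mapsto Y^*$ is an isometry with
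\begin{equation}\label{eq:pair}
\D Y=\sqrt\Lambda\,Y^*,\qquad\D Y^*=\sqrt\Lambda\,Y-(N-2)Y^* .
\end{equation}
For $N=2$, the functions $Y$ and $Y^*$ span all $\K$-valued harmonics of degree $\ell$. For $N=3$, their orthogonal complement consists of imaginary harmonics and is invariant under $\D$. We choose in it an orthonormal basis of eigenvectors, $\D W=\sigma W$ with $\sigma\le\ell$.

In this way we obtain an orthonormal basis of $L^2(\Sph^n;\K)$. It consists of a real constant, imaginary constants, pairs $(Y,Y^*)$ and, when $N=3$, the functions $W$. Expand $U(r\omega)$ in this basis. The coefficients of degree $\ell$ lie in $\mathcal H_\Lambda$. Since
\[
|\nabla(GU)|^2=|\partial_r(gU)|^2+\frac{g^2}{r^2}|\nabla_{\Sph^n}(\omega U)|^2,
\]
\eqref{eq:angular} and \eqref{eq:pair} show that the right-hand side of \eqref{eq:key} minus the left-hand side is an absolutely convergent sum of terms of the following four types.
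\begin{enumerate}
\item[(i)] The coefficient $f$ of the real constant contributes $\F_0(f)$.
\item[(ii)] The coefficient $h$ of an imaginary constant contributes $\F_0(h)+\mu q_0(h)$. By hypothesis, $\int_0^1hr^n\,dr=0$.
\item[(iii)] A component $fY+hY^*$ contributes
\[
\F_\Lambda(f)+\F_\Lambda(h)+\mu q_\Lambda(h)+\int_0^\infty g^2\bigl(2(N-2)h^2-4\sqrt\Lambda\,fh\bigr)r^{n-2}\,dr .
\]
\item[(iv)] For $N=3$, a component $hW$ contributes
\[
\F_\Lambda(h)+\mu q_\Lambda(h)-2\sigma\int_0^\infty g^2h^2\,dr .
\]
\end{enumerate}

\subsection{The nonradial components}
We use Hardy inequalities of the following form. Let $\xi$ be continuous and piecewise $C^1$ on $(0,\infty)$, with $\xi^2+|\xi'|\le C(1+r^{-2})$. Expanding $\int(h'+\xi h)^2r^n\,dr\ge0$ and integrating by parts, we obtain, for $\Lambda>0$,
\begin{equation}\label{eq:hardy}
q_\Lambda(h)\ge\int_0^\infty\bigl(\Lambda+t(T-\alpha^2)\bigr)h^2r^{n-2}\,dr,\qquad T:=\xi'+\frac nr\xi-\xi^2 .
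\end{equation}
In both lemmas below we write $m=\Lambda-n\ge0$, so that
\begin{equation}\label{eq:Pm}
P_\Lambda=(\gamma-\theta'^2)t-ng^2+m\chi .
\end{equation}

\begin{lemma}\label{lem:pair}
Each term of type {\rm(iii)} is positive unless $f=h=0$.
\end{lemma}

\begin{proof}
Take
\[
\xi=\frac{(N+1)r+r^3}2\quad(r\le1),\qquad\xi=\frac32+\frac n{2r}\quad(r\ge1).
\]
By \eqref{eq:FL} and \eqref{eq:hardy}, the term (iii) is at least
\[
\int_0^\infty\bigl(P_\Lambda f^2-4\sqrt\Lambda\,g^2fh+R_\Lambda h^2\bigr)r^{n-2}\,dr,
\]
where
\[
R_\Lambda:=P_\Lambda+2(N-2)g^2+\mu\bigl(\Lambda+t(T-\alpha^2)\bigr).
\]
It therefore suffices to prove, for $r\ne1$, that
\begin{equation}\label{eq:det}
P_\Lambda>0,\qquad P_\Lambda R_\Lambda>4\Lambda g^4 .
\end{equation}

\textbf{The region $r>1$.}
Here $g=1$, $\chi=\theta'=0$ and $T=-\frac94+\frac{n(n-2)}{4t}$. By \eqref{eq:numbers}, $P_\Lambda=\gamma t-n>7$, and
\begin{align*}
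R_\Lambda&=(\gamma-\alpha^2-2.25)\,t-1.25+\Lambda\ge\Lambda-0.4&&(N=2),\\
R_\Lambda&=(\gamma-0.8\alpha^2-1.8)\,t+0.8\Lambda\ge0.8\Lambda&&(N=3).
\end{align*}
In both cases $R_\Lambda\ge0.6\Lambda$, which gives \eqref{eq:det}.

\textbf{The region $r<1$.}
A direct computation gives
\begin{align*}
T&=3-0.25t-1.5t^2-0.25t^3\ge3-0.25t-1.75t^2&&(N=2),\\
T&=6-1.5t-2t^2-0.25t^3\ge6-1.5t-2.25t^2&&(N=3).
\end{align*}
By \eqref{eq:Pm},
\begin{align*}
R_\Lambda&=(\gamma-\theta'^2-\alpha^2)t+tT+\chi+m(\chi+\mu)&&(N=2),\\
R_\Lambda&=(\gamma-\theta'^2-0.8\alpha^2)t+0.8\,tT+1.6+m(\chi+\mu)&&(N=3).
\end{align*}
From \eqref{eq:numbers} and \eqref{eq:theta} we have
\begin{equation}\label{eq:slack}
\begin{aligned}
\gamma-\theta'^2&\ge6,&\qquad\gamma-\theta'^2-\alpha^2&\ge0.3&&\quad(N=2),\\
\gamma-\theta'^2&\ge7.5,&\qquad\gamma-\theta'^2-0.8\alpha^2&\ge-0.4&&\quad(N=3).
\end{aligned}
\end{equation}
Set $\delta=1-\Gamma$. Lemma~\ref{lem:profile} gives $g^2\le\Gamma$ and $\chi\ge\delta$. Consequently,
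\[
P_\Lambda\ge X+m\delta,\qquad R_\Lambda\ge Z+m(\delta+\mu),
\]
where
\begin{equation}\label{eq:XZ}
\begin{aligned}
X&=6t-\Gamma,&\quad Z&=\delta+3.3t-0.25t^2-1.75t^3&&\quad(N=2),\\
X&=7.5t-2\Gamma,&\quad Z&=1.6+4.4t-1.2t^2-1.8t^3&&\quad(N=3).
\end{aligned}
\end{equation}
By Lemma~\ref{lem:polynomial}, both lower bounds are positive and their product exceeds $4(m+n)\Gamma^2\ge4\Lambda g^4$. This proves \eqref{eq:det}.
\end{proof}

\begin{lemma}\label{lem:extra}
Let $N=3$. Each term of type {\rm(iv)} is positive unless $h=0$.
\end{lemma}

\begin{proof}
This time take $\xi=\frac83r-\frac1r$ for $r\le1$ and $\xi=\frac53$ for $r\ge1$. Then
\[
T=\frac{40}3-\frac{64}9t-\frac2t\quad(r<1),\qquad T=\frac{10}{3r}-\frac{25}9\quad(r>1).
\]
By \eqref{eq:FL}, \eqref{eq:hardy} and $\sigma\le\ell$, the term (iv) is at least $\int_0^\infty I_\ell h^2\,dr$, where
\[
I_\ell:=P_\Lambda+0.8\bigl(\Lambda+t(T-\alpha^2)\bigr)-2\ell g^2 .
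\]
Since $m=(\ell-1)(\ell+2)$, we have
\[
I_\ell-I_1=m(\chi+0.8)-2(\ell-1)g^2\ge0 .
\]
It remains to consider
\[
I_1=(\gamma-\theta'^2-0.8\alpha^2)t-4g^2+1.6+0.8\,tT .
\]
For $r<1$, \eqref{eq:profile} and \eqref{eq:slack} give
\[
I_1\ge t\Bigl(\frac4{15}+\frac{104}{45}t-2t^2\Bigr)>0 .
\]
For $r>1$, the bound $\gamma-0.8\alpha^2>2.4$ gives
\[
I_1\ge\Bigl(2.4-\frac{20}9\Bigr)t+\frac83r-2.4>0 .\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Proposition~\ref{prop:key}]
Since $\gamma>n$, \eqref{eq:F0} shows that the term (i) is nonnegative. It vanishes only if $f=0$ for $r>1$ and $f/\phi$ is constant for $r<1$.

Consider a term of type (ii). The radial Neumann eigenfunctions of $\B$ are $r^{-\nu}J_\nu(\kappa r)$ with $J_{\nu+1}(\kappa)=0$, together with the constants. Hence the first nonzero radial Neumann eigenvalue is $\beta^2$. As $\int_0^1hr^n\,dr=0$, we obtain
\[
\int_0^1h'^2r^n\,dr\ge\beta^2\int_0^1h^2r^n\,dr .
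\]
Together with \eqref{eq:F0}, this yields
\[
\F_0(h)+\mu q_0(h)\ge\mu\gamma\int_0^1h^2r^n\,dr+(\gamma-n-\mu\alpha^2)\int_1^\infty h^2r^n\,dr .
\]
By \eqref{eq:numbers}, $\gamma-n-\mu\alpha^2>0$. So this term is positive unless $h=0$.

Lemmas~\ref{lem:pair} and~\ref{lem:extra} cover the remaining terms. Summing, we obtain \eqref{eq:key} and the assertion about equality.
\end{proof}

\section{Choice of the center and proofs of the main results}\label{sec:finish}

\subsection{The orthogonality conditions}

\begin{lemma}\label{lem:center}
Let $u_1,\dots,u_k$ be real orthonormal functions in $L^2(\R^N)$. There exist $a\in\R^N$ and $c\in\K^k\setminus\{0\}$ such that $U=\sum_ju_jc_j$ satisfies
\begin{equation}\label{eq:orth}
\int_{\R^N}u_i(x)\,G(x-a)\,U(x)\,dx=0\quad(1\le i\le k),\qquad\int_{a+\B}\im U\,dx=0 .
\end{equation}
\end{lemma}

\begin{proof}
Define a $k\times k$ matrix over $\K$, depending continuously on $a$, by
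\[
M(a)_{ij}:=\int_{\R^N}G(x-a)\,u_i(x)u_j(x)\,dx .
\]
The first condition in \eqref{eq:orth} reads $M(a)c=0$. By dominated convergence,
\begin{equation}\label{eq:infinity}
M(a)+\frac a{|a|}I_k\longrightarrow0\qquad(|a|\to\infty).
\end{equation}
Suppose that $M(a)$ is injective on $\K^k$ for every $a$.

If $N=2$, then $\det M(a)$ is a continuous function on $\C$ without zeros. By \eqref{eq:infinity}, its winding number on a large circle is $k\ne0$, which is impossible.

If $N=3$, we make $\HH^k$ a complex vector space by right multiplication by $\ii_1$, and set $A(a)c:=M(a)c\,\ii_1$. The operator $A(a)$ is complex linear. It is Hermitian, because $M(a)$ is a symmetric matrix with imaginary entries. Being invertible for all $a$, it has positive spectral subspaces which form a complex vector bundle over $\R^3$. This bundle is trivial.

By \eqref{eq:infinity}, on a large sphere $|a|=\rho$ the linear homotopy from $A(a)$ to
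\[
c\longmapsto-\omega\,c\,\ii_1,\qquad\omega=a/\rho,
\]
consists of invertible Hermitian operators. The positive subspace of the last operator is the sum of $k$ copies of the complex line $\{q\in\HH:\omega q=q\,\ii_1\}$. The unit circles of these lines are the fibers of the Hopf map $q\mapsto q\,\ii_1\bar q$. Hence the restriction of the bundle to the sphere has first Chern number $\pm k\ne0$, a contradiction.

Thus $M(a)c=0$ for some $a$ and some $c\ne0$. Let $p=\int_{a+\B}U\,dx$. If $p\ne0$, replace $c$ by $c\bar p$. This preserves the equation $M(a)c=0$ and turns $p$ into the real number $|p|^2$. The second condition in \eqref{eq:orth} follows.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[\bf Proof of Theorem~\ref{thm:potential}]
After a dilation, we may assume that $\lambda_k=\alpha^2$. Let $u_1,\dots,u_k$ be real orthonormal eigenfunctions for $\lambda_1,\dots,\lambda_k$. Take $a$ and $U$ from Lemma~\ref{lem:center}, and translate so that $a=0$. Write
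\[
Q^V_\lambda(U):=Q_\lambda(U)+\int_\Omega V|U|^2\,dx .
\]
Each real component of $U$ lies in the real span of $u_1,\dots,u_k$. Therefore
\[
Q^V_{\alpha^2}(U)\le0,\qquad Q^V_{\alpha^2}(\im U)\le0 .
\]

Since $G$ is bounded and Lipschitz, the real components of $\Psi:=GU$ belong to the form domain. By \eqref{eq:orth}, they are orthogonal to $u_1,\dots,u_k$. Also $\Psi\ne0$, because $|\Psi|=g|U|$. Using the min--max principle, Proposition~\ref{prop:key} and $V|\Psi|^2\le V|U|^2$, we obtain
\begin{equation}\label{eq:chain}
(\lambda_{k+1}-\beta^2)\int_\Omega|\Psi|^2\,dx\le Q^V_{\beta^2}(\Psi)\le Q^V_{\alpha^2}(U)+\mu\,Q^V_{\alpha^2}(\im U)\le0 .
\end{equation}
Hence $\lambda_{k+1}\le\beta^2=K_N\lambda_k$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:main}]
Inequality \eqref{eq:main} is the case $V=0$ of Theorem~\ref{thm:potential}. The sets described in the statement give equality, since removing a set of zero capacity does not change $H^1_0$. For this and the other facts about capacity used below, see \cite[Section~3.3]{HenrotPierre}.

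Conversely, suppose that $\lambda_k(\Omega)=\alpha^2$ and $\lambda_{k+1}(\Omega)=\beta^2$. Then equality holds throughout \eqref{eq:chain}. By Proposition~\ref{prop:key}, $U$ is a nonzero multiple of $\phi\mathbf 1_\B$.

As a finite sum of eigenfunctions, $U$ is real analytic in $\Omega$. It is nonzero in $\B$ and vanishes outside $\overline\B$. Hence every component of $\Omega$ that meets $\B$ is contained in $\B$. In particular, $\Omega_1:=\Omega\setminus\B$ is open, and $\Omega$ is disconnected unless $\Omega\subset\B$. Moreover, $U\in H^1_0(\Omega)$ vanishes quasi-everywhere outside $\Omega$, while $\phi>0$ in $\B$. So $\B\setminus\Omega$ has zero capacity, and the spectrum of $\Omega$ is the union of the spectra of $\B$ and $\Omega_1$.

The ball has exactly one eigenvalue below $\beta^2$. Thus $\Omega_1$ has exactly $k-1$ eigenvalues below $\beta^2$, and all of them are at most $\alpha^2$. If $k=1$, this is the asserted description. If $k\ge2$, then $\Omega_1$ is nonempty, so $\Omega$ is disconnected. Applying \eqref{eq:main} to $\Omega_1$ gives
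\[
\beta^2\le\lambda_k(\Omega_1)\le K_N\lambda_{k-1}(\Omega_1)\le K_N\alpha^2=\beta^2 .
\]
Hence $\Omega_1$ gives equality at the index $k-1$, with $\lambda_{k-1}(\Omega_1)=\alpha^2$. Induction on $k$ completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:prescribe}]
Necessity follows from Theorem~\ref{thm:main}. By scaling, it remains to realize every ratio $\lambda_{k+1}/\lambda_k$ in $[1,K_N)$.

Let $L^2=(k^2-1)/3$. On the rectangle $(0,L)\times(0,1)$, the modes $(k,1)$ and $(1,2)$ have the same eigenvalue, and exactly $k-1$ modes lie below them. So the ratio is $1$. For $N=3$, take the product of this rectangle with $(0,1/2)$.

For the other values, let $e_1$ be the first coordinate vector. For $1/2\le\rho\le1$ and $0<\eps<1/4$, set
\[
\Omega_{0,\rho}:=B(\rho e_1,\rho)\cup\bigcup_{j=1}^kB\bigl((1-2j)e_1,1\bigr),\qquad
\Omega_{\eps,\rho}:=\Omega_{0,\rho}\cup\bigcup_{j=0}^{k-1}B(-2je_1,\eps).
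\]
The set $\Omega_{0,\rho}$ is a chain of disjoint tangent balls. Its ratio $\lambda_{k+1}/\lambda_k$ equals $\min\{K_N,\rho^{-2}\}$, which is $K_N$ at $\rho=1/2$ and $1$ at $\rho=1$. The sets $\Omega_{\eps,\rho}$ are connected Lipschitz domains, increasing in $\eps$ and in $\rho$.

We use two standard consequences of the min--max principle and Rellich's theorem. First, the eigenvalues converge along an increasing sequence of open sets with bounded union. Second, they converge along a decreasing sequence of bounded open sets $D_i\supset D$ with $|D_i\setminus D|\to0$, provided that every function in $H^1(\R^N)$ vanishing almost everywhere outside $D$ belongs to $H^1_0(D)$. This proviso holds for Lipschitz domains. It also holds for $\Omega_{0,\rho}$, since such a function has zero trace on each sphere.

Thus the eigenvalues of $\Omega_{\eps,\rho}$ are continuous in $\rho$, and they tend to those of $\Omega_{0,\rho}$ as $\eps\downarrow0$. Given a number in $(1,K_N)$, choose $\eps$ so small that it lies between the ratios of $\Omega_{\eps,1}$ and $\Omega_{\eps,1/2}$. The intermediate value theorem gives the required $\rho$.
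\end{proof}

\appendix

\section{A polynomial inequality}\label{sec:polynomial}

All decimal numbers in this appendix are exact.

\begin{lemma}\label{lem:polynomial}
Let $0<t<1$, $\Gamma=\frac t2(5-4t+t^2)$ and $\delta=1-\Gamma$, and let $X,Z$ be given by \eqref{eq:XZ}. Then $X,Z,\delta>0$, and for every $m\ge0$,
\begin{equation}\label{eq:polynomial}
(X+m\delta)\bigl(Z+m(\delta+\mu)\bigr)-4(m+n)\Gamma^2>0 .
\end{equation}
\end{lemma}

\begin{proof}
Substitute $t=y/(1+y)$ with $y>0$, and let a hat denote multiplication by $(1+y)^3$. Then
\[
\widehat\delta=1+0.5y,\qquad2\widehat\Gamma=5y+6y^2+2y^3,
\]
and
\begin{align*}
\widehat X&=3.5y+9y^2+5y^3,&\widehat Z&=1+3.8y+6.35y^2+1.3y^3&&(N=2),\\
\widehat X&=2.5y+9y^2+5.5y^3,&\widehat Z&=1.6+9.2y+12.4y^2+3y^3&&(N=3).
\end{align*}
This proves the first assertion. Put $\widehat\mu=\mu(1+y)^3$. After multiplication by $(1+y)^6$, the left-hand side of \eqref{eq:polynomial} becomes $A_0+mA_1+m^2A_2$, where
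\[
A_0=\widehat X\widehat Z-4n\widehat\Gamma^2,\qquad
A_1=\widehat X(\widehat\delta+\widehat\mu)+\widehat Z\widehat\delta-4\widehat\Gamma^2,\qquad
A_2=\widehat\delta(\widehat\delta+\widehat\mu).
\]
Their coefficients are as follows.
\[
\begin{array}{cc|rrrrrrr}
&&1&y&y^2&y^3&y^4&y^5&y^6\\\hline
&A_0&0&3.5&-2.7&1.425&24.7&19.45&2.5\\
N=2&A_1&1&11.3&13.5&-3.525&-7.35&0&1\\
&A_2&2&4.5&4.75&2.5&0.5&0&0\\\hline
&A_0&0&4&-12.6&2.6&57.7&47.2&8.5\\
N=3&A_1&1.6&14.5&15.45&-8.8&-14.95&-3.6&0.4\\
&A_2&1.8&3.8&3.85&2&0.4&0&0
\end{array}
\]
Let $d=2.5$ for $N=2$ and $d=8.1$ for $N=3$, so that $2\sqrt{0.4d}$ equals $2$ and $3.6$, respectively. We claim that
\begin{gather*}
A_0>d\,y^4(y+2)^2,\qquad A_2\ge0.4\,y^2(y+2.5)^2,\\
A_1>-2\sqrt{0.4d}\;y^3(y+2)(y+2.5).
\end{gather*}
The last two inequalities hold coefficient by coefficient. For the first, the difference of the two sides is at least $y(3.5-2.7y+14.7y^3)$ if $N=2$, and at least $y(4-12.6y+25.3y^3)$ if $N=3$. Both are positive, since the inequality of arithmetic and geometric means gives
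\[
1.75+1.75+14.7y^3>10y,\qquad2+2+25.3y^3>13y .
\]
Consequently,
\[
A_0+mA_1+m^2A_2>\Bigl(\sqrt d\,y^2(y+2)-m\sqrt{0.4}\,y(y+2.5)\Bigr)^2\ge0 .\qedhere
\]
\end{proof}

\end{document}
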